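\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\W}{W}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ricci}{Ricci}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\title{Width and equidistribution of connected minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed manifold of dimension $n$, $3\le n\le 7$. We show that for a $C^\infty$-generic Riemannian metric there is a sequence of connected closed embedded minimal hypersurfaces whose normalized volume measures converge to the normalized volume measure of $M$. This removes the averaging from the equidistribution theorem of Marques, Neves and Song.

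Our second result concerns an arbitrary metric $g$. We construct metrics $g_p\to g$ and equidistributed embedded $g_p$-minimal cycles whose volumes are asymptotic to the $p$-widths of $(M,g)$. The proof uses sweep-outs that are nearly optimal for a whole family of metrics at once, and a min-max problem in which the metric is one of the unknowns.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Results}

By the work of Almgren, Pitts \cite{Pitts} and Schoen and Simon \cite{SS}, a closed Riemannian manifold of dimension $n$, $3\le n\le 7$, contains a smooth closed embedded minimal hypersurface. It is now known to contain infinitely many \cite{MN,Song}. Our main result says that, for a typical metric, a single one of these hypersurfaces can fill the manifold as evenly as we wish.

Throughout the paper $M$ is closed and connected. A property of metrics is \emph{generic} if it holds on a countable intersection of open dense sets in the $C^\infty$ topology.

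\begin{theorem}\label{thm:main}
Let $M$ have dimension $n$, $3\le n\le 7$. For a generic metric $g$ on $M$ there is a sequence of connected smooth closed embedded minimal hypersurfaces $\Sigma_j\subset(M,g)$ such that
\begin{equation}\label{eq:functions}
\lim_{j\to\infty}\frac1{\Vol_{n-1}(\Sigma_j)}\int_{\Sigma_j}f=\frac1{\Vol(M)}\int_M f
\end{equation}
for every continuous function $f$. More generally, for every continuous symmetric $2$-tensor $h$,
\begin{equation}\label{eq:tensors}
\lim_{j\to\infty}\frac1{\Vol_{n-1}(\Sigma_j)}\int_{\Sigma_j}\tr_{\Sigma_j}h=\frac{n-1}{n\Vol(M)}\int_M\tr h .
\end{equation}
\end{theorem}

Here $\tr_\Sigma h$ is the trace of $h$ over the tangent space of $\Sigma$, so \eqref{eq:functions} is the case $h=fg$ of \eqref{eq:tensors}. Marques, Neves and Song \cite{MNS} proved the corresponding statement for the averages
\[
\frac{\int_{\Sigma_1}f+\dots+\int_{\Sigma_j}f}{\Vol_{n-1}(\Sigma_1)+\dots+\Vol_{n-1}(\Sigma_j)} .
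\]
The hypersurfaces in their sum may cross one another, and their theorem does not say that any one of them is spread out.

\begin{corollary}\label{cor:dense}
The hypersurfaces $\Sigma_j$ converge to $M$ in the Hausdorff distance. Moreover, every smoothly embedded $(n-1)$-disc in $M$, however small, meets $\Sigma_j$ for all large $j$.
\end{corollary}

Theorem \ref{thm:main} follows from two results that need no genericity. To state them we use the following terminology.

\begin{definition}\label{def:cycle}
A \emph{$g$-minimal cycle} is a finite sum $V=\sum m_i\Sigma_i$, where the $m_i$ are positive integers and the $\Sigma_i$ are pairwise disjoint connected smooth closed embedded minimal hypersurfaces of $(M,g)$. We write $\int_V=\sum m_i\int_{\Sigma_i}$ and $\Vol_{n-1}(V)=\int_V1$. For $V\ne0$ we set
\[
D_g(V,h)=\frac1{\Vol_{n-1}(V)}\int_V\tr_Vh-\frac{n-1}{n\Vol(M,g)}\int_M\tr_g h\,dV_g .
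\]
Suppose that the metrics $g_j$ converge smoothly to a metric $g$. A sequence of $g_j$-minimal cycles $V_j$ is \emph{equidistributed} if $D_{g_j}(V_j,h)\to0$ for every continuous symmetric $2$-tensor $h$.
\end{definition}

Let $\W^p(M,g)$ denote the $p$-width of $(M,g)$. This is the min-max volume of $p$-parameter sweep-outs of $M$ by hypersurfaces; see Section \ref{sec:widths}.

\begin{theorem}\label{thm:cycles}
Let $g$ be any metric on $M$, $3\le n\le7$. There are metrics $g_p$ converging smoothly to $g$ as $p\to\infty$, and an equidistributed sequence of $g_p$-minimal cycles $V_p$, such that
\[
\lim_{p\to\infty}\frac{\Vol_{n-1}(V_p)}{\W^p(M,g)}=1 .
\]
\end{theorem}

When the Ricci curvature is positive, any two closed minimal hypersurfaces meet, so $V_p$ has only one component. In general $V_p$ could have many components, lying in different parts of $M$ or interlaced at a small scale. The next theorem shows that this does no harm.

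\begin{theorem}\label{thm:components}
Let $n\ge3$ and let $V_j$ be an equidistributed sequence of $g_j$-minimal cycles. Then one can choose a component $\Sigma_j$ of each $V_j$ so that the sequence $\Sigma_j$ is equidistributed.
\end{theorem}

Two natural questions are not settled here. We do not know whether Theorem \ref{thm:main} holds for every metric. Also, the volume of $V_p$ is only asymptotic to the $p$-width and its multiplicities are not controlled. Thus we do not prove that the hypersurfaces realizing $\W^p$ exactly are equidistributed.

\subsection{Previous work}

Gromov \cite{Gromov} proposed to regard the widths $\W^p$ as a non-linear analogue of the spectrum of the Laplacian. He and Guth \cite{Guth} showed that they grow like $p^{1/n}$. Glynn-Adey and Liokumovich \cite{GL} followed this analogy to prove that
\[
\W^p(M)\le C(n)\,p^{\frac1n}\Vol(M)^{\frac{n-1}n}
\]
when $\Ricci\ge0$, and to bound $\W^1$ in every conformal class. They deduced volume bounds for minimal hypersurfaces. Wang \cite{Wang} extended the conformal bound to all $p$. Liokumovich, Marques and Neves \cite{LMN} proved the Weyl law conjectured by Gromov.

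In the same analogy minimal hypersurfaces play the role of eigenfunctions, and one wants to know how they are distributed; see the survey \cite{Marques}. Irie, Marques and Neves \cite{IMN} deduced from the Weyl law that their union is dense for a generic metric. Marques, Neves and Song \cite{MNS} then proved equidistribution on average. Gaspar and Guaraco \cite{GG2} obtained versions of these results through the Allen--Cahn equation. Recently De Rosa and Halavati \cite{DH} proved a Weyl law for anisotropic integrands and applied it to equidistribution in the Grassmann bundle. In the opposite direction, Song and Zhou \cite{SZ} showed that generically there are sequences of minimal hypersurfaces that concentrate along any given stable one. To our knowledge, equidistribution of individual hypersurfaces for generic metrics has remained open, even for $n=3$ and positive Ricci curvature.

The averaging in \cite{MNS} has a definite source. The derivative of $\W^p$ with respect to the metric is given by integration over a minimal cycle. By the Weyl law, $p^{-1/n}\W^p$ is uniformly close to a smooth function of the metric. But a Lipschitz function that is close to a constant need not have small gradient anywhere. One only knows that some convex combination of its gradients is small. To go further we use the sweep-outs themselves, and not only their min-max values.

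Several of our tools are borrowed. Transplanting a sweep-out from a flat space by cutting and pasting is the method of \cite{LMN}. We also use Struwe's monotonicity trick \cite{Struwe}, a special case of Dold's fixed point transfer \cite{Dold}, and the Baire category argument of \cite{IMN}. Our use of Reilly's formula on the two sides of a minimal hypersurface goes back to Choi and Wang \cite{CW}. A min-max problem with a non-local penalty, imposed there on the enclosed volume, appears in the work of Mazurowski and Zhou \cite{MZ}.

\subsection{Plan of the paper}

The idea of the proof of Theorem \ref{thm:cycles} is as follows. Let $g_s$ be a finite-dimensional family of metrics of volume one. Consider the functional
\[
\Sigma\longmapsto\max_s\big(p^{-\frac1n}\Vol_{n-1}(\Sigma,g_s)-K|s|^2\big).
\]
A critical point of it is minimal for the metric $g_s$ at which the maximum is attained. Moreover, the gradient in $s$ of its normalized volume equals $2Ks$. So it suffices to find a critical point with $s$ small. Such a point exists if the min-max value is almost independent of $K$. We carry this out with the Allen--Cahn energy in place of the volume.

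In Section \ref{sec:widths} we recall the facts about widths and the Allen--Cahn equation that we need.

In Section \ref{sec:family} we construct nearly optimal sweep-outs of $(M,g_s)$ that depend continuously on $s$.

In Section \ref{sec:one} we combine them, by a fixed point argument, into one sweep-out that is nearly optimal for the functional above.

In Section \ref{sec:minmax} we find the critical point and prove Theorem \ref{thm:cycles}.

In Section \ref{sec:disjoint} we prove Theorem \ref{thm:components}. This section is independent of the previous ones.

In Section \ref{sec:generic} we prove Theorem \ref{thm:main} and Corollary \ref{cor:dense}.

\section{Widths and phase transitions}\label{sec:widths}

Fix a smooth even function $F:\R\to[0,\infty)$ with $F(t)=\frac14(1-t^2)^2$ on $[-2,2]$, with $F'>0$ on $(1,\infty)$, and with $F''$ equal to a positive constant for large $|t|$. Put $\sigma=\int_{-1}^1\sqrt{2F}$. For $\eps>0$ the \emph{Allen--Cahn energy} of $u\in H^1(M)$ on a set $U$ is
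\[
E_{\eps,g}(u;U)=\frac1\sigma\int_U\Big(\frac\eps2|\nabla u|^2+\frac{F(u)}\eps\Big)dV_g .
\]
We omit $U$ when $U=M$. The sublevel sets of $E_{\eps,g}$ are bounded in $H^1(M)$. Its critical points solve $\eps^2\Delta u=F'(u)$. They are smooth, and $|u|\le1$ by the maximum principle.

We use \v Cech cohomology with $\Z_2$ coefficients. Let $X$ be a compact metric space with a free involution $x\mapsto-x$, and let $\lambda\in H^1(X/\pm)$ be the class of the double cover. We write $\ind X$ for the supremum of all $p$ with $\lambda^p\neq0$. If there is an odd continuous map $X\to X'$, then $\ind X\le\ind X'$.

\begin{definition}[\cite{GG1}]
A \emph{$p$-sweep-out} of $M$ is a compact set $A=-A\subset H^1(M)\setminus\{0\}$ with $\ind A\ge p$. We set
\[
\W^p_\eps(M,g)=\inf_A\max_{u\in A}E_{\eps,g}(u),
\]
where $A$ ranges over all $p$-sweep-outs.
\end{definition}

Truncation at $\pm1$ is an odd continuous map of $H^1(M)\setminus\{0\}$ to itself that does not increase the energy. So in this definition we may assume that $|u|\le1$ for all $u\in A$.

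The $p$-width $\W^p(M,g)$ is defined in the same way, with families of mod $2$ flat $(n-1)$-cycles in place of functions and mass in place of energy \cite{MN,LMN}. We use it only through the following theorem. The first statement is due to Dey \cite{Dey} and the second to Liokumovich, Marques and Neves \cite{LMN}; see also \cite{GG2}.

\begin{theorem}\label{thm:weyl}
There is a constant $a_n>0$ such that every closed Riemannian manifold of dimension $n\ge3$ satisfies
\[
\lim_{\eps\to0}\W^p_\eps(M,g)=\W^p(M,g),\qquad
\lim_{p\to\infty}p^{-\frac1n}\W^p(M,g)=a_n\Vol(M,g)^{\frac{n-1}n}.
\]
\end{theorem}

We say that a statement holds \emph{for $p$ large and then $\eps$ small} if there is $p_0$ such that, for every $p\ge p_0$, it holds for all $\eps$ below a positive number depending on $p$.

Minimal hypersurfaces are obtained from the next theorem, due to Hutchinson and Tonegawa \cite{HT}, Tonegawa and Wickramasekera \cite{TW}, and Guaraco \cite{Guaraco}. For the formulation with smoothly converging metrics see \cite{Man}.

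\begin{theorem}\label{thm:limit}
Let $3\le n\le7$, let $g_i\to g$ smoothly, and let $\eps_i\to0$. Let $u_i$ be critical points of $E_{\eps_i,g_i}$ whose energies and Morse indices are uniformly bounded. After passing to a subsequence, there is a $g$-minimal cycle $V$, possibly zero, such that
\[
\frac1\sigma\int_Mf\Big(\frac{\eps_i}2|\nabla u_i|^2+\frac{F(u_i)}{\eps_i}\Big)dV_{g_i}\to\int_Vf,
\qquad
\frac{\eps_i}\sigma\int_Mh(\nabla u_i,\nabla u_i)\,dV_{g_i}\to\int_Vh(\nu,\nu)
\]
for all continuous functions $f$ and symmetric $2$-tensors $h$. Here $\nu$ is a local unit normal of $V$.
\end{theorem}

\section{Sweep-outs that depend continuously on the metric}\label{sec:family}

In Sections \ref{sec:family}--\ref{sec:minmax}, $B\subset\R^k$ is the closed ball of radius $r$ about the origin, and $\{g_s\}_{s\in B}$ is a smooth family of metrics on $M$, \emph{all of volume one}. Each $g_s$ has a sweep-out with energy about $a_np^{1/n}$. We show that these sweep-outs can be chosen continuously in $s$.

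\begin{proposition}\label{prop:family}
Let $\delta>0$. For $p$ large and then $\eps$ small there are a compact metric space $X$ with a free involution and $\ind X\ge p$, and a continuous map $z:B\times X\to H^1(M)$, such that $z(s,-x)=-z(s,x)$ and
\[
E_{\eps,g_s}(z(s,x))\le(a_n+\delta)\,p^{\frac1n}\qquad\text{for all }(s,x)\in B\times X.
\]
\end{proposition}

We will cut a flat torus into cubes, change the shape of each cube, and paste the results into $M$. The first lemma says that the cost of a cut does not depend on $p$ or $\eps$.

Let $P$ be a relatively compact open set in a manifold, with boundary contained in finitely many smoothly embedded closed $(n-1)$-simplices. Let $\chi_P=\min\{1,\eps^{-1}\dist(\cdot,P^c)\}$, where the distance is taken in a fixed background metric.

\begin{lemma}\label{lem:cut}
Given $\gamma>0$ and a compact family of metrics near $\overline P$, there is a constant $C$ such that
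\[
E_{\eps,g}(\chi_Pw;P)\le(1+\gamma)E_{\eps,g}(w;P)+C
\]
for all $g$ in the family, all $\eps\in(0,1)$, and all $w\in H^1(P)$ with $|w|\le1$.
\end{lemma}

\begin{proof}
The set $P\cap\{\chi_P<1\}$ has volume at most $C\eps$, and nothing changes outside it. On this set $F(\chi_Pw)\le\frac14$ and
$|\nabla(\chi_Pw)|^2\le(1+\gamma)|\nabla w|^2+C(1+\gamma^{-1})\eps^{-2}$.
\end{proof}

The second lemma changes the flat metric on a cube.

\begin{lemma}\label{lem:shear}
There is an integer $m=m(n)$ with the following property. Let $Q=(0,\eta)^n$, let $\gamma>0$, and let $G(s)$, $s\in B$, be a continuous family of positive definite matrices of determinant one. Then there is a constant $C$ such that, for every $\eps\in(0,1)$, there are linear maps $R_s:H^1(Q)\to H^1_0(Q)$ for which $(s,v)\mapsto R_sv$ is continuous and
\[
|R_sv|\le1,\qquad E_{\eps,G(s)}(R_sv;Q)\le(1+\gamma)^mE_{\eps,I}(v;Q)+C\qquad\text{whenever }|v|\le1 .
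\]
\end{lemma}

\begin{proof}
A \emph{shear} is a linear map that adds a multiple $tx_b$ of one coordinate to another coordinate $x_a$. We call $(a,b)$ its type. By the Cholesky decomposition $G(s)=L(s)^TL(s)$, where $L(s)$ is continuous, upper triangular, and has positive diagonal entries with product one.

A unipotent upper triangular matrix is a product of shears whose coefficients are its entries. A positive diagonal matrix of determinant one is a product of $n-1$ matrices, each acting on two consecutive coordinates as
\[
\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix}=w(t)\,w(-1),\qquad
w(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-t^{-1}&1\end{pmatrix}\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad t>0.
\]
Hence $L(s)=S_1(s)\cdots S_{m-1}(s)$, where $m$ depends only on $n$ and each $S_l(s)$ is a shear of a fixed type, continuous in $s$. Put $G_0=I$ and $G_l=S_l^TG_{l-1}S_l$. Then $G_{m-1}=G(s)$.

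For $v\in H^1_0(Q)$ let $\tilde v\in H^1_{loc}(\R^n)$ be its $\eta\Z^n$-periodic extension. For a shear $S$, the map $x\mapsto Sx \bmod\eta\Z^n$ is a measure preserving bijection of $[0,\eta)^n$. Indeed, it rotates each circle in the direction of $x_a$. Therefore
\begin{equation}\label{eq:shear}
E_{\eps,G_l}(\tilde v\circ S_l;Q)=E_{\eps,G_{l-1}}(v;Q).
\end{equation}
Given $v\in H^1(Q)$, define
\[
v_0=\chi_Qv,\qquad v_l=\chi_Q\cdot(\tilde v_{l-1}\circ S_l(s)),\qquad R_sv=v_{m-1}.
\]
Each step is linear, is jointly continuous in $s$ and the function, and preserves the bound $|v|\le1$. The energy estimate follows from \eqref{eq:shear} and $m$ applications of Lemma \ref{lem:cut}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:family}]
By Moser's argument \cite{Moser}, which works equally for densities, there are diffeomorphisms $f_s$, smooth in $s$, such that all the metrics $f_s^*g_s$ have the same volume density. The map $(s,u)\mapsto u\circ f_s^{-1}$ is continuous on $B\times H^1(M)$ and linear in $u$. So we may assume that all $g_s$ have the same volume density.

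Near each point there is a chart in which this density is Lebesgue measure. To obtain one, replace the first coordinate of any chart by the integral of the density in that coordinate. Triangulate $M$ so finely that each closed $n$-simplex lies in such a chart.

Fix $\gamma>0$. For each simplex take the cubes of the grid of side $\eta$ in its chart that meet the simplex. Call the open cubes obtained from all the simplices $Q_1,\dots,Q_N$. Let $P_i$ be the intersection of $Q_i$ with the interior of its simplex. The sets $P_i$ are disjoint and cover $M$ up to measure zero. Let $G_i(s)$ be the matrix of $g_s$ at the center of $Q_i$; it has determinant one. If $\eta$ is small, then the cubes lie in their charts and
\begin{equation}\label{eq:cubes}
N\eta^n\le1+\gamma,\qquad(1+\gamma)^{-1}G_i(s)\le g_s\le(1+\gamma)G_i(s)\quad\text{on }Q_i,\text{ for all }s\in B .
\end{equation}
We fix such an $\eta$.

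The flat torus $T=\R^n/(N\eta\Z\times\eta\Z^{n-1})$ consists of $N$ cubes of side $\eta$. We identify them with $Q_1,\dots,Q_N$ by translations. Let $X\subset H^1(T)$ be a $p$-sweep-out whose elements are bounded by one and have energy at most $\W^p_\eps(T)+1$. Let $R^i_s$ be the maps that Lemma \ref{lem:shear} gives for $Q_i$ and $G_i(s)$. Define
\[
z(s,x)=\sum_{i=1}^N\chi_{P_i}\,R^i_s(x|_{Q_i})\in H^1(M).
\]
This map is continuous and odd in $x$. By Lemmas \ref{lem:cut} and \ref{lem:shear} and by \eqref{eq:cubes},
\[
E_{\eps,g_s}(z(s,x))\le(1+\gamma)^{m+2}\big(\W^p_\eps(T)+1\big)+C,
\]
where $C$ does not depend on $p,\eps,s$ or $x$. Since $\Vol(T)\le1+\gamma$, Theorem \ref{thm:weyl} shows that the right side is at most $(1+\gamma)^{m+3}a_np^{1/n}$ for $p$ large and then $\eps$ small. It remains to choose $\gamma$ with $(1+\gamma)^{m+3}a_n\le a_n+\delta$.
\end{proof}

\section{One sweep-out for a family of metrics}\label{sec:one}

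Write $e_s(u)=p^{-1/n}E_{\eps,g_s}(u)$. In local coordinates the energy density depends on $s$ only through the smooth coefficients $g_s^{ab}\sqrt{\det g_s}$ and $\sqrt{\det g_s}$. So there is a constant $C_0\ge1$, depending only on the family of metrics, such that
\begin{equation}\label{eq:C0}
e_0(u)\le C_0e_s(u),\qquad|\nabla_se_s(u)|+\|\nabla_s^2e_s(u)\|\le C_0e_0(u).
\end{equation}
Set
\[
\Lambda=C_0(a_n+2),\qquad K_0=C_0\Lambda(1+r^{-1}),\qquad\mathcal O=\{u\in H^1(M):e_0(u)<\Lambda\}.
\]
It is important that $\Lambda$ and $K_0$ do not depend on $p$ or $\eps$. For given $p$ we always take $\eps$ so small that $e_0(0)\ge\Lambda$. Then $\mathcal O$ is a bounded symmetric open set that does not contain $0$.

\begin{definition}
For $K\ge K_0$ and $u\in H^1(M)$ let
\[
\Phi_K(u)=\max_{s\in B}\big(e_s(u)-K|s|^2\big).
\]
\end{definition}

The functional $\Phi_K$ is continuous and even. It is non-increasing and $r^2$-Lipschitz in $K$, and $\Phi_K\ge e_0$.

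\begin{lemma}\label{lem:Phi}
For $u\in\mathcal O$ the maximum is attained at a unique point $s=s_K(u)$, which depends continuously on $u$. It satisfies $s_K(-u)=s_K(u)$ and
\begin{equation}\label{eq:multiplier}
\nabla_se_s(u)=2Ks .
\end{equation}
If $H\subset C^\infty(M)$ is a finite-dimensional subspace, then $\Phi_K(u)$ is smooth in $(K,u)$ for $u\in H\cap\mathcal O$. At such a point, with $s=s_K(u)$,
\begin{equation}\label{eq:derivatives}
\partial_K\Phi_K(u)=-|s|^2,\qquad d\Phi_K(u)=de_s(u),\qquad\operatorname{rank}\big(d^2\Phi_K(u)-d^2e_s(u)\big)\le k ,
\end{equation}
where $d$ denotes differentiation along $H$.
\end{lemma}

\begin{proof}
By \eqref{eq:C0} and the choice of $K_0$, the function $s\mapsto e_s(u)-K|s|^2$ has negative definite Hessian on $B$ and negative radial derivative on $\partial B$. So it has a unique maximum point, which is interior and non-degenerate. Continuity and evenness follow from uniqueness. Smoothness follows from the implicit function theorem applied to \eqref{eq:multiplier}.

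The first two formulas in \eqref{eq:derivatives} hold because the derivative in $s$ vanishes at the maximum. Differentiating the second one gives
$d^2\Phi_K=d^2e_s+\sum_{i=1}^kd(s_K)_i\otimes d(\partial_{s_i}e_s)$.
\end{proof}

We want a sweep-out on which $\Phi_{K_0}$ is at most $a_n+\delta$. The function $z(s,x)$ has small energy for the metric $g_s$. So we keep only those pairs $(s,x)$ for which $s$ is the maximum point associated with $z(s,x)$. The next lemma shows that enough pairs remain. It is a special case of the results of \cite{Dold}, and we include the proof.

\begin{lemma}\label{lem:fixed}
Let $X$ be a compact metric space with a free involution. Let $\zeta:B\times X\to B$ be continuous, with $\zeta(s,-x)=\zeta(s,x)$. Then the set $Y=\{(s,x):\zeta(s,x)=s\}$, with the involution $(s,x)\mapsto(s,-x)$, satisfies $\ind Y\ge\ind X$.
\end{lemma}

\begin{proof}
Let $\bar X$ and $\bar Y$ be the quotients. It is enough to show that the projection $\bar Y\to\bar X$ is injective on cohomology. Let $B'$ be the ball of radius $2r$ and let $Z=B'\times\bar X$. Extend $\zeta$ to $Z$ by the radial retraction $B'\to B$. The zero set of $\psi(s,x)=s-\zeta(s,x)$ is $\bar Y$.

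Suppose that $\alpha\in H^*(\bar X)$ and that its pull-back $\alpha'\in H^*(Z)$ vanishes on $\bar Y$. By continuity of \v Cech cohomology, $\alpha'$ vanishes on a compact neighborhood $Z_1$ of $\bar Y$, which we may take disjoint from $\partial B'\times\bar X$. So $\alpha'$ comes from $H^*(Z,Z_1)$.

Let $Z_2$ be the closure of $Z\setminus Z_1$, and let $\tau$ generate $H^k(\R^k,\R^k\setminus\{0\})$. Since $\psi\neq0$ on $Z_2$, the class $\psi^*\tau$ is defined in $H^k(Z,Z_2)$. The product of the two relative classes lies in $H^*(Z,Z_1\cup Z_2)=0$. Hence $\alpha'\smile\psi^*\tau=0$ in $H^*(Z,\partial B'\times\bar X)$.

The maps $s-t\zeta(s,x)$, $0\le t\le1$, do not vanish on $\partial B'\times\bar X$. Therefore $\alpha'\smile\psi^*\tau$ is the cross product of $\alpha$ with the generator of $H^k(B',\partial B')$. By the suspension isomorphism $\alpha=0$.
\end{proof}

\begin{proposition}\label{prop:one}
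Let $\delta\in(0,1)$. For $p$ large and then $\eps$ small there is a $p$-sweep-out $A\subset\mathcal O$ with $\max_A\Phi_{K_0}\le a_n+\delta$.
\end{proposition}

\begin{proof}
Take $z$ from Proposition \ref{prop:family}. By \eqref{eq:C0} its image lies in $\mathcal O$. Apply Lemma \ref{lem:fixed} to $\zeta=s_{K_0}\circ z$ and let $A=z(Y)$. Then $A$ is a $p$-sweep-out. If $u=z(s,x)$ with $(s,x)\in Y$, then $s_{K_0}(u)=s$, and so
\[
\Phi_{K_0}(u)=e_s(z(s,x))-K_0|s|^2\le a_n+\delta.\qedhere
\]
\end{proof}

\section{Min-max with a variable metric}\label{sec:minmax}

\begin{proposition}\label{prop:critical}
There is a constant $C$, depending only on the family $\{g_s\}$, with the following property. Let $\delta\in(0,\frac1{10})$. For $p$ large and then $\eps$ small there are $s\in B$ and a critical point $u$ of $E_{\eps,g_s}$, of Morse index at most $p+k$, such that
\begin{equation}\label{eq:critical}
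|s|+|e_s(u)-a_n|+|\nabla_se_s(u)|\le C\sqrt\delta .
\end{equation}
\end{proposition}

\begin{proof}
Fix $p$ and $\eps$ such that Proposition \ref{prop:one} gives a sweep-out $A$ and such that $p^{-1/n}\W^p_\eps(M,g_0)\ge a_n-\delta$. We first solve a finite-dimensional problem, where ordinary Morse theory applies.

\smallskip
\emph{Step 1: a family of Morse functions.}
Let $H_l$ be the span of the first $l$ eigenfunctions of the Laplacian of $g_0$, and let $\Pi_l$ be the orthogonal projection onto $H_l$. The maps $\Pi_l$ converge to the identity uniformly on compact subsets of $H^1(M)$. So for large $l$ the set $\Pi_lA\subset H_l\cap\mathcal O$ is a $p$-sweep-out on which $\Phi_{K_0}\le a_n+2\delta$.

For a symmetric bilinear form $q$ on $H_l$ put
\[
\Psi_K(u)=\Phi_K(u)+q(u,u),\qquad u\in H_l\cap\mathcal O .
\]
Since $0\notin\mathcal O$, the map $(u,q)\mapsto d\Psi_K(u)\in H_l^*$ is a submersion. By Sard's theorem, for each $K$ the function $\Psi_K$ is Morse for almost every $q$. By Fubini's theorem we can choose $q$ such that $|q(u,u)|\le l^{-1}\|u\|_{H^1}^2$ and $\Psi_K$ is Morse for almost every $K\in[K_0,2K_0]$.

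For large $l$ we have $|q(u,u)|\le\delta$ on $H_l\cap\mathcal O$. Then $e_0\le a_n+1+\delta<\Lambda$ on the set $\{\Psi_K\le a_n+1\}$, so this set is compact.

\smallskip
\emph{Step 2: the choice of $K$.}
Define
\[
c(K)=\inf\{t\le a_n+1:\ \ind\{\Psi_K\le t\}\ge p\}.
\]
This function is non-increasing and Lipschitz. The inequality $\Phi_K\ge e_0$ bounds it from below, and the sweep-out $\Pi_lA$ bounds it from above:
\begin{equation}\label{eq:pinched}
a_n-2\delta\le c(K)\le a_n+3\delta\qquad\text{for }K\in[K_0,2K_0].
\end{equation}
Hence $c'(K)$ exists and $-c'(K)\le5\delta/K_0$ on a set of positive measure. We fix $K\in(K_0,2K_0)$ in this set such that $\Psi_K$ is Morse.

\smallskip
\emph{Step 3: a critical point with small $s$.}
By compactness and the implicit function theorem, the following holds for $K'$ near $K$. The critical points of $\Psi_{K'}$ with value at most $a_n+\frac12$ are non-degenerate, and they lie on finitely many smooth branches $K'\mapsto u(K')$, each of constant index.

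For such $K'$ there is a critical point of index at most $p$ at the level $c=c(K')$. Suppose not. For small $t>0$ the space $\{\Psi_{K'}\le c+t\}/\pm$ is then obtained, up to homotopy, from $\{\Psi_{K'}\le c-t\}/\pm$ by attaching cells of dimension greater than $p$. So restriction is injective on $H^p$. Thus $\lambda^p\ne0$ on the smaller space, contrary to the definition of $c$.

It follows that one branch of index at most $p$ satisfies $c(K')=\Psi_{K'}(u(K'))$ along a sequence $K'\downarrow K$, and hence also at $K'=K$. Put $u_l=u(K)$, $K_l=K$ and $s_l=s_K(u_l)$. Since $u_l$ is critical, \eqref{eq:derivatives} gives $c'(K)=\partial_K\Psi_K(u_l)=-|s_l|^2$. Together with \eqref{eq:multiplier} and \eqref{eq:pinched} this yields
\begin{equation}\label{eq:galerkin}
|s_l|^2\le\frac{5\delta}{K_0},\qquad|e_{s_l}(u_l)-a_n|\le14\delta,\qquad\big|\nabla_se_s(u_l)|_{s=s_l}\big|=2K_l|s_l|\le4\sqrt{5K_0\delta}.
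\end{equation}
Write $q_l$ for the form $q$. By \eqref{eq:derivatives},
\begin{equation}\label{eq:almost}
de_{s_l}(u_l)+2q_l(u_l,\cdot)=0\quad\text{on }H_l,
\end{equation}
and the form $d^2e_{s_l}(u_l)+2q_l$ has index at most $p+k$ on $H_l$.

\smallskip
\emph{Step 4: the limit $l\to\infty$.}
Along a subsequence $s_l\to s$, and $u_l\to u$ weakly in $H^1$, strongly in $L^2$, and almost everywhere. Test \eqref{eq:almost} with $v_l=u_l-\Pi_lu$, which tends to zero weakly in $H^1$ and strongly in $L^2$. Since $F'$ is Lipschitz and $q_l\to0$, we get $\int\langle\nabla u_l,\nabla v_l\rangle\to0$, where the integral is taken in the metric $g_{s_l}$. Also $\int\langle\nabla\Pi_lu,\nabla v_l\rangle\to0$ by weak convergence. Subtracting, we see that $u_l\to u$ strongly in $H^1$.

Therefore $u$ is a critical point of $E_{\eps,g_s}$, and \eqref{eq:galerkin} gives \eqref{eq:critical}. Suppose that the second variation at $u$ is negative definite on a space of dimension $p+k+1$. We may take this space inside some $H_{l_0}$. Since $F''$ is bounded and continuous, $d^2e_{s_l}(u_l)+2q_l$ is negative definite on it for large $l$. This contradicts Step 3.
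\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cycles}]
By scaling we may assume that $\Vol(M,g)=1$. Choose smooth symmetric $2$-tensors $h_1,h_2,\dots$ with $\int_M\tr_gh_i\,dV_g=0$ which, together with $g$, span a dense subspace of the continuous symmetric $2$-tensors. Fix $k$. For $s$ in a small ball $B\subset\R^k$ put
\[
\hat g_s=g+\sum_{i=1}^ks_ih_i,\qquad g_s=\Vol(M,\hat g_s)^{-\frac2n}\,\hat g_s .
\]
These metrics have volume one, $g_0=g$, and $\dot g^i_s:=\partial_{s_i}g_s=h_i+O(|s|)$. Differentiating the energy gives
\[
\partial_{s_i}E_{\eps,g_s}(u)=\frac1{2\sigma}\int_M\Big[\tr_{g_s}\dot g^i_s\,\Big(\frac\eps2|\nabla u|^2+\frac{F(u)}\eps\Big)-\eps\,\dot g^i_s(\nabla u,\nabla u)\Big]dV_{g_s}.
\]

Fix a small $\delta$ and let $p\ge p_0(k,\delta)$. Apply Proposition \ref{prop:critical} along a sequence $\eps\to0$, and pass to a subsequence along which the parameters converge to some $s\in B$. The energies and the indices are bounded, so Theorem \ref{thm:limit} gives a $g_s$-minimal cycle $V$. The derivative above converges to
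\[
\frac12\int_V\big(\tr_{g_s}\dot g^i_s-\dot g^i_s(\nu,\nu)\big)=\frac12\int_V\tr_V\dot g^i_s .
\]
So \eqref{eq:critical} becomes
\[
|s|+\big|p^{-\frac1n}\Vol_{n-1}(V)-a_n\big|+p^{-\frac1n}\max_{i\le k}\Big|\int_V\tr_V\dot g^i_s\Big|\le C\sqrt\delta .
\]
Here $C$ depends on $k$ but not on $\delta$ or $p$. Since $\int_M\tr_{g_s}h_i\,dV_{g_s}=O(|s|)$, we conclude that $|D_{g_s}(V,h_i)|\le C\sqrt\delta$ for $i\le k$, with a larger constant of the same kind.

Now choose $\delta$ small in terms of $k$. We obtain a number $p_k$ such that, for every $p\ge p_k$, there are a metric $g'$ and a $g'$-minimal cycle $V$ with
\[
\|g'-g\|_{C^k}\le\tfrac1k,\qquad\big|p^{-\frac1n}\Vol_{n-1}(V)-a_n\big|\le\tfrac1k,\qquad\max_{i\le k}|D_{g'}(V,h_i)|\le\tfrac1k .
\]
We may assume that $p_k$ is strictly increasing. For $p_k\le p<p_{k+1}$ let $(g_p,V_p)$ be this pair. The functionals $D_{g_p}(V_p,\cdot)$ are uniformly bounded on continuous tensors. They vanish on $g_p$ and tend to zero on each $h_i$. Hence the sequence $V_p$ is equidistributed. The statement about volumes follows from Theorem \ref{thm:weyl}.
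\end{proof}

\section{Disjoint minimal hypersurfaces}\label{sec:disjoint}

In this section we prove Theorem \ref{thm:components}. The main point is that any definite fraction of an equidistributed cycle is again equidistributed. The proof uses both the disjointness of the components and the tensor form of equidistribution.

\begin{proposition}\label{prop:part}
Let $n\geq3$ and let $V_j$ be an equidistributed sequence of $g_j$-minimal cycles. Let $V_j'$ be obtained from $V_j$ by discarding some components. If
\[
\liminf_j\frac{\Vol_{n-1}(V'_j)}{\Vol_{n-1}(V_j)}>0,
\]
then the sequence $V'_j$ is equidistributed.
\end{proposition}

\begin{proof}
We may assume that the metrics $g_j$ and their limit $g$ have volume one. It is enough to find an equidistributed subsequence of any given subsequence, so we pass to subsequences freely.

Let $\mu_j$ be the volume measure of $V_j$, divided by its total mass. Let $\iota_j$ equal $1$ on $V'_j$ and $0$ on the other components. We identify tensors of different types using the metric. Equidistribution says that
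\begin{equation}\label{eq:isotropic}
\mu_j\rightharpoonup dV_g,\qquad(\nu\otimes\nu)\,\mu_j\rightharpoonup\tfrac1ng\,dV_g .
\end{equation}
Since $0\le\iota_j\le1$, we may assume that
\[
\iota_j\mu_j\rightharpoonup\theta\,dV_g,\qquad\iota_j(\nu\otimes\nu)\,\mu_j\rightharpoonup\Theta\,dV_g ,
\]
where the function $\theta$ and the tensor field $\Theta$ are bounded and measurable. We claim that
\begin{equation}\label{eq:claim}
\Theta=\tfrac1n\theta g .
\end{equation}

Assume this for the moment. Since $V_j'$ is minimal, $\int(\dv\xi-\langle\nabla_\nu\xi,\nu\rangle)\,\iota_j\,d\mu_j=0$ for every smooth vector field $\xi$. In the limit we get $\frac{n-1}n\int_M\theta\dv\xi=0$, so $\theta$ is constant. This constant is positive by hypothesis. Then \eqref{eq:claim} says that $V'_j$ is equidistributed.

To prove \eqref{eq:claim}, fix a smooth function $b$ on $M$. Consider the signed measures $\rho_j=(\iota_j-b)\mu_j$. Their total masses $m_j$ converge to $m=\int_M(\theta-b)$. Let $\varphi_j$ and $\varphi$ be the solutions with mean zero of
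\[
\Delta_{g_j}\varphi_j=\rho_j-m_j,\qquad\Delta_g\varphi=\theta-b-m .
\]

\smallskip
\emph{Step 1: convergence of the potentials.}
The Green's functions of $g_j$ are bounded in absolute value by $C\dist(x,y)^{2-n}$, and they converge to that of $g$ uniformly away from the diagonal. By the monotonicity formula, every ball of radius $t$ has $\mu_j$-measure at most $Ct^{n-1}$. So the ball of radius $t$ about $x$ contributes at most $Ct$ to the Green's integral for $\varphi_j(x)$, uniformly in $j$ and $x$. The same holds for $\varphi$. Since $\rho_j\rightharpoonup(\theta-b)\,dV_g$, it follows that $\varphi_j\to\varphi$ uniformly. Consequently
\begin{equation}\label{eq:dirichlet}
\int_M|\nabla\varphi_j|^2=-\int\varphi_j\,d\rho_j\longrightarrow-\int_M\varphi\,(\theta-b)=\int_M|\nabla\varphi|^2 .
\end{equation}

\smallskip
\emph{Step 2: Reilly's formula.}
Let $\Sigma$ be the support of $V_j$. It is a smooth embedded hypersurface, and $\rho_j$ has a smooth density $w$ with respect to its volume measure. The function $\varphi_j$ is a single layer potential. Thus it is continuous on $M$, it is smooth up to $\Sigma$ from each side, and its normal derivative jumps by $w$ across $\Sigma$. Let $Z_j$ be its Hessian on $M\setminus\Sigma$. In the sense of distributions on $M$,
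\begin{equation}\label{eq:hessian}
\nabla^2\varphi_j=Z_j+(\nu\otimes\nu)\,\rho_j .
\end{equation}

Cut $M$ along $\Sigma$ to obtain a compact manifold $\Omega$ whose boundary is a double cover of $\Sigma$. Reilly's formula \cite{Reilly} states that, for $f$ smooth on $\Omega$,
\[
\int_\Omega(\Delta f)^2-|\nabla^2f|^2-\Ricci(\nabla f,\nabla f)
=\int_{\partial\Omega}2f_{\mathbf n}\,\Delta_{\partial\Omega}f+Hf_{\mathbf n}^2+\mathrm{II}(\nabla^{\partial\Omega}f,\nabla^{\partial\Omega}f).
\]
Here $f_{\mathbf n}$ is the outward normal derivative, and $H$ and $\mathrm{II}$ are the mean curvature and the second fundamental form of the boundary.

We apply this to $f=\varphi_j$. We have $H=0$. At the two points over a point of $\Sigma$ the forms $\mathrm{II}$ are opposite and the tangential gradients agree, so the last terms cancel. The two outward normal derivatives add up to $-w$. Hence the right side equals $-2\int\Delta_\Sigma\varphi_j\,d\rho_j$. Now integrate by parts on $\Sigma$. The function $\iota_j$ and the multiplicities are constant on each component, and $\Delta_\Sigma b=\tr_\Sigma\nabla^2b$ by minimality. We obtain
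\begin{equation}\label{eq:reilly}
\int_M|Z_j|^2=m_j^2-\int_M\Ricci(\nabla\varphi_j,\nabla\varphi_j)-2\int\varphi_j\,\tr_\Sigma\nabla^2b\;d\mu_j .
\end{equation}

\smallskip
\emph{Step 3: the limit.}
By \eqref{eq:isotropic} and Step 1, the last integral in \eqref{eq:reilly} converges to
\[
\frac{n-1}n\int_M\varphi\,\Delta b=\frac{n-1}n\int_M(\theta-b-m)\,b .
\]
The Ricci curvatures of the metrics $g_j$ are uniformly bounded. We also have $|m|+\|\nabla\varphi\|_{L^2}\le C\|\theta-b\|_{L^2}$. By \eqref{eq:dirichlet} and \eqref{eq:reilly}, a subsequence of $Z_j$ converges weakly in $L^2$ to a tensor $Z$ with
\[
\|Z\|_{L^2}^2\le C\|\theta-b\|_{L^2}^2+2\|\theta-b\|_{L^2}\|b\|_{L^2},
\]
where $C$ does not depend on $b$. Passing to the limit in \eqref{eq:hessian} gives
\[
\Theta-\tfrac1nb\,g=\nabla^2\varphi-Z .
\]
Finally let $b\to\theta$ in $L^2$. Then $Z\to0$ in $L^2$ and $\varphi\to0$ in $H^1$, so the right side tends to zero as a distribution. This proves \eqref{eq:claim}.
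\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:components}]
Fix a continuous symmetric $2$-tensor $h$ and a number $t>0$. Let $V'_j$ consist of those components $\Sigma$ of $V_j$ for which $D_{g_j}(\Sigma,h)\ge t$. If $V'_j\ne0$, then $D_{g_j}(V'_j,h)$ is a convex combination of these numbers, so it is at least $t$. By Proposition \ref{prop:part}, applied to subsequences, $\Vol_{n-1}(V'_j)/\Vol_{n-1}(V_j)\to0$. The same holds for $-h$.

Hence, given finitely many tensors and $t>0$, for all large $j$ some component $\Sigma$ of $V_j$ has $|D_{g_j}(\Sigma,h)|<t$ for each of these tensors $h$. A diagonal argument over a countable dense set of tensors finishes the proof.
\end{proof}

\section{Generic metrics}\label{sec:generic}

A closed minimal hypersurface is \emph{non-degenerate} if its Jacobi operator, acting on sections of the normal bundle, has trivial kernel.

\begin{proof}[Proof of Theorem \ref{thm:main}]
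Fix a sequence $h_1,h_2,\dots$ that is dense in the space of continuous symmetric $2$-tensors. Let $\mathcal U_k$ be the set of metrics $g$ that have a connected non-degenerate closed embedded minimal hypersurface $\Sigma$ with
\begin{equation}\label{eq:Uk}
|D_g(\Sigma,h_i)|<\tfrac1k\qquad\text{for }i=1,\dots,k .
\end{equation}
By the implicit function theorem, a non-degenerate minimal hypersurface persists under small changes of the metric and varies continuously (see \cite{White}). So $\mathcal U_k$ is open.

We show that $\mathcal U_k$ is dense. By Theorems \ref{thm:cycles} and \ref{thm:components}, every non-empty open set of metrics contains a metric $g$ with a connected closed embedded minimal hypersurface $\Sigma$ that satisfies \eqref{eq:Uk}. We make $\Sigma$ non-degenerate as in \cite{IMN}. Let $\psi$ be a smooth function equal to $\dist(\cdot,\Sigma)^2$ near $\Sigma$. In the metric $e^{2t\psi}g$ the hypersurface $\Sigma$ is still minimal and has the same induced metric. The second variation of its volume along a normal field $\xi$ increases by $2(n-1)t\int_\Sigma|\xi|^2$. So all eigenvalues are shifted by $2(n-1)t$. For small $t>0$ the hypersurface is therefore non-degenerate, and \eqref{eq:Uk} still holds.

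If $g\in\bigcap_k\mathcal U_k$, we obtain connected closed embedded minimal hypersurfaces $\Sigma_k$ with $D_g(\Sigma_k,h_i)\to0$ for every $i$. By density $D_g(\Sigma_k,h)\to0$ for every continuous $h$. This is \eqref{eq:tensors}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dense}]
By \eqref{eq:functions}, every ball meets $\Sigma_j$ for large $j$. This gives the Hausdorff convergence.

Suppose that an embedded disc $S$ is disjoint from infinitely many $\Sigma_j$. Choose a small open ball $U$ that $S$ divides into two halves $U_+$ and $U_-$. For these $j$ the hypersurface $\Sigma_j\cap U_+$ has no boundary in $U$. Hence $\int_{\Sigma_j\cap U_+}\dv_{\Sigma_j}\xi=0$ for every smooth vector field $\xi$ with compact support in $U$. Since $\partial U_+$ has volume zero, \eqref{eq:tensors} applies to the symmetric part of $\nabla\xi$ multiplied by the characteristic function of $U_+$. We get $\int_{U_+}\dv\xi=0$. This is false if $\xi$ has non-zero flux through $S$.
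\end{proof}

\begin{remark}
In positive Ricci curvature one can stay in a conformal class. Take $h_i=f_ig$ in the proof of Theorem \ref{thm:cycles}. Then the metrics $g_p$ are conformal to $g$, and the cycles $V_p$ satisfy \eqref{eq:functions}. If $\Ricci(g)>0$, then $V_p$ has a single component for large $p$, by Frankel's theorem, so Theorem \ref{thm:components} is not needed. The perturbation in the proof of Theorem \ref{thm:main} is conformal as well. Thus, for $3\le n\le7$, a generic metric of positive Ricci curvature in a given conformal class has connected closed embedded minimal hypersurfaces that satisfy \eqref{eq:functions}.
\end{remark}

\end{document}
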